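\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\zq}{{\mathbb Q}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\uu}{{\mathfrak u}}
\newcommand{\gl}{{\mathfrak{gl}}_n}
\newcommand{\sll}{{\mathfrak{sl}}_n}
\newcommand{\X}{{\mathcal X}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\cts}{\mathrm{cts}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Homology of Congruence Subgroups]{Rational Homology of Congruence Subgroups over Rings of Finite Stable Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
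\subjclass{Primary 20J05, 20H05; Secondary 19B14, 19D55, 17B56}

\begin{abstract}
Let $I$ be an ideal in a ring of stable rank at most $s$, where $s\ge 3$. We show that in degrees up to $n-s$ the rational homology of the congruence subgroup $GL_n(I)$ is assembled from the $K$-theory of $I$ and an explicit complex of Lie algebra chains. In particular it is an algebraic representation of $SL_n(\zz)$. We deduce rational homological stability with slope one for $GL_n$ over every ring of finite stable rank. We also compute, in degrees up to $n-3$, the cohomology of the kernels of the maps from $SL_n(\zz[t])$ and $SL_n(\zz[t,t^{-1}])$ to $SL_n(\zz)$. In this range the first kernel is pseudo-nilpotent; the second is not, once $n\ge 9$.
\end{abstract}

\maketitle

The congruence subgroup attached to a two-sided ideal $I$ in a ring $R$ is the kernel $GL_n(I)$ of the map $GL_n(R)\ra GL_n(R/I)$. If $I$ is nilpotent, then its rational homology is that of the Lie algebra $\gl(I_\zq)$, where $I_\zq=I\otimes\zq$. In general one can try to approximate the group by its nilpotent quotients. A group $\pi$ is called {\em pseudo-nilpotent} if this loses nothing, that is, if the map
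$$H^\bullet_{\cts}(\pi,\zq)=\varinjlim H^\bullet(\pi/\Gamma^r\pi,\zq)\lra H^\bullet(\pi,\zq)$$
is bijective, where $\Gamma^\bullet\pi$ is the lower central series. Knudson \cite{knudson} found the Malcev completion of the kernel $K(R)$ of $SL_n(R)\ra SL_n(\zz)$ for $R=\zz[t]$ and $R=\zz[t,t^{-1}]$, and from it the relative completion of $SL_n(R)$. He ended by asking whether $K(R)$ is pseudo-nilpotent.

Here we describe the rational homology of $GL_n(I)$ for an arbitrary ideal in a ring of finite stable rank, in all degrees up to $n$ minus a constant. There are two ingredients. The first is the connected $K$-theory space $B(I)$ of the nonunital ring $I$. The second is the subcomplex
$$N_\bullet(I_\zq)=\sum_{\uu}\textstyle\bigwedge^\bullet(\uu\otimes I_\zq)\ \subset\ \bigwedge^\bullet\gl(I_\zq)$$
of the Chevalley--Eilenberg complex, where $\uu$ runs over the $SL_n(\zq)$-conjugates of the strictly upper triangular matrices. Denote its homology by $\N_\bullet(I_\zq)$. Call an $SL_n(\zz)$-module {\em algebraic} if it is a direct sum of finite dimensional rational representations of $SL_n(\zq)$. Fix an integer $s\ge 3$ which bounds the stable rank of $R$, and let $n>s$.

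\medskip

\noindent{\bf Theorem.} {\em Let $F(I)$ be the homotopy fiber of $BGL_n(I)\ra B(I)$. There is a natural map $\N_q(I_\zq)\ra H_q(F(I),\zq)$ which is bijective for $q<n-s$ and surjective for $q=n-s$. For $i\le n-s$, the $SL_n(\zz)$-module $H_i(GL_n(I),\zq)$ is algebraic and its invariant part is $H_i(B(I),\zq)$.}

\medskip

The Lie algebra $\gl(I_\zq)$ has a parallel description with the same ``fiber'' $\N_\bullet$ (Proposition \ref{liess}). Thus, in this range, the group is obtained from its Lie algebra by replacing cyclic homology with $K$-theory. We use this to prove the following.

\medskip

\noindent{\bf Theorem.} {\em Let $i\le n-s$.
\begin{enumerate}
\item The map $H_i(GL_n(R),\zq)\ra H_i(GL(R),\zq)$ is bijective.
\item If $R$ is commutative and Noetherian, then for every ideal $I$ the maps $H_i(GL_n(I^r),\zq)\ra H_i(B(I^r),\zq)$, $r\ge 1$, form a pro-isomorphism.
\end{enumerate}}

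\medskip

The second statement says that the difference between a congruence subgroup and its $I$-adic completion is purely $K$-theoretic. For Knudson's groups it can be computed. If $\lambda$ is a partition of size less than $n$, let $V_\lambda$ be the irreducible $SL_n(\zq)$-module of highest weight $\sum_{(a,b)\in\lambda}(L_a-L_{n+1-b})$. Here the sum is over the boxes of $\lambda$, and $L_1,\dots,L_n$ are the weights of $\zq^n$.

\medskip

\noindent{\bf Theorem.} {\em For $i\le n-3$ we have
$$H^i(K(\zz[t]),\zq)\cong H^i_{\cts}(K(\zz[t]),\zq)\cong\bigoplus_{|\lambda|=i}V_\lambda .$$
In the same degrees, $H^\bullet(K(\zz[t,t^{-1}]),\zq)$ is the tensor product of its continuous cohomology with a polynomial ring on invariant classes of degrees $6,10,14,\dots$. In particular, $K(\zz[t,t^{-1}])$ is not pseudo-nilpotent if $n\ge 9$.}

\medskip

\noindent{\em Remark.} The slope of the range is optimal, since the cokernel of the map $H_{n+1}(GL_n({\mathbb C}),\zq)\ra H_{n+1}(GL({\mathbb C}),\zq)$ is the nonzero group $K^M_{n+1}({\mathbb C})\otimes\zq$ \cite{ns}. For $\zz[t]$ the bound $n-3$ cannot be replaced by $n-1$, since $H^2(SL_3(\zz[t]),\zq)$ is infinite dimensional \cite{ck}. We do not settle degree $n-2$. Accordingly, we prove nothing about the cases $n=3,4$ of the conjecture on $H^2(SL_n(R),\zq)$ in \cite{knudson}.

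\medskip

For rings of integers, stability and independence of the level go back to Borel \cite{borel}, and a range of slope one was obtained by Li and Sun \cite{lisun}; both use analysis. Stability with slope one is also known for rings with many units \cite{ns} and, after inverting $2$, for a class of rings containing the Euclidean domains \cite{kmp,bms}. For general rings the best range known to us is van der Kallen's, of slope one half \cite{vdk}. The homology of congruence subgroups over general rings has been studied by Charney \cite{charney} and, through representation stability, in \cite{putman,ganli,djament}. The last three papers control its growth with $n$, and \cite{djament} identifies the leading term. For $n=\infty$, part (2) of the second theorem follows from the work of Suslin and Wodzicki \cite{sw} and its pro-version \cite{gh,morrow}, and the limit $n=\infty$ of the third theorem can be extracted from this.

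The idea of passing from groups to Lie algebras through Volodin's unions of triangular subgroups is due to Goodwillie \cite{goodwillie} and to Suslin and Wodzicki \cite{sw}. The slope comes from Suslin's stability theorem for Volodin's $K$-groups \cite{suslin2}. The main new step is to apply that theorem twice: once to $I$, and once to the vector space $I_\zq$ with the zero product. In the second application a comparison of weights identifies the homology of the Volodin model.

From now on all homology has rational coefficients, and $n\ge 4$. Ideals and algebras need not have a unit. If $M$ is an algebraic module, then $M'$ denotes the sum of its nontrivial irreducible submodules. An inverse system is {\em pro-zero} if each term receives the zero map from some later term. Such systems are closed under subquotients and extensions.

\section{Volodin Spaces}\label{volodin}

This section collects the results that we shall quote. If $\sigma$ is a partial order on $\{1,\dots,n\}$, let $\uu_\sigma\subset M_n(\zz)$ be the span of the matrix units $e_{ij}$ with $i<_\sigma j$, and put $U_\sigma(R)=1+\uu_\sigma\otimes R$. Set
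$$X_n(R)=\bigcup_\sigma BU_\sigma(R)\subset BGL_n(R),\qquad X(R)=\bigcup_n X_n(R).$$
Let $V_n(R)$ be the homotopy fiber of $X_n(R)\ra BGL_n(R)$. Volodin's unstable $K$-groups are $K_{i,n}(R)=\pi_{i-1}V_n(R)$. Write $\sr R$ for the stable rank of $R$.

\begin{theorem}[\cite{suslin1}; \cite{suslin2}, Thm. 4.1]\label{suslin}
Let $R$ be a ring.
\begin{enumerate}
\item The space $X(R)$ is acyclic, and $X(R)\ra BGL(R)\ra BGL(R)^+$ is a homotopy fibration.
\item The map $K_{i,n}(R)\ra K_{i,n+1}(R)$ is surjective for $n\ge\sr R+i-1$ and bijective for $n\ge \sr R+i$. \hfill$\qed$
\end{enumerate}
\end{theorem}

Let $\X_n(R)$ be the homotopy pullback of $X(R)$ to $BGL_n(R)$. By (1) it is the homotopy fiber of $BGL_n(R)\ra BGL(R)^+$. The natural map $X_n(R)\ra\X_n(R)$ lies over $BGL_n(R)$, and on fibers it is $V_n(R)\ra V_\infty(R)$. Since $GL_n(R)$ permutes the components of $V_n(R)$ transitively, (2) gives the following.

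\begin{cor}\label{conn}
The map $X_n(R)\ra\X_n(R)$ is $(n-\sr R)$-connected. \hfill$\qed$
\end{cor}

A commutative Noetherian ring of dimension $d$ has stable rank at most $d+1$, and the stable rank is unchanged on dividing by a nilpotent ideal \cite{bass}. Vaserstein \cite[Thm. 4]{vaserstein} showed that an ideal $I\subset R$ has a stable rank, independent of $R$, and that $\sr I\le\sr R\le\max(\sr I,1+\sr R/I)$. Hence
\begin{equation}\label{sr}
\sr(\zz\ltimes I)\le s\qquad\text{if }\sr R\le s\text{ and }s\ge 3,
\end{equation}
where $\zz\ltimes I$ is obtained from $I$ by adjoining a unit. The group $GL_n(I)$ depends only on $I$, so we may work with this ring in place of $R$.

Let $\oo$ be $\zz$ or $\zq$, let $I$ be an $\oo$-algebra, and put $I^+=\oo\ltimes I$. We take $\oo=\zz$ unless we say otherwise. Define $B(I)$ and $F(I)$ by the diagram
$$\begin{array}{ccccc}
F(I)&\ra&\X_n(I^+)&\ra&\X_n(\oo)\\
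\downarrow&&\downarrow&&\downarrow\\
BGL_n(I)&\ra&BGL_n(I^+)&\ra&BGL_n(\oo)\\
\downarrow&&\downarrow&&\downarrow\\
B(I)&\ra&BGL(I^+)^+&\ra&BGL(\oo)^+
\end{array}$$
whose rows and columns are homotopy fibrations. The bottom row splits, so $B(I)$ is a connected infinite loop space. We write $K_j(I)=\pi_jB(I)$.

The space $\X_n(\oo)$ is connected, and the image of $\pi=\pi_1\X_n(\oo)$ in $GL_n(\oo)$ is $SL_n(\oo)$. Pulling the middle column back to $\X_n(\oo)$ gives a family of fibrations $F(I)\ra BGL_n(I)\ra B(I)$. The family of bases is trivial, because $\X_n(\oo)\ra BGL(\oo)^+$ comes with a null-homotopy. So $\pi$ acts on this fibration over the identity of $B(I)$. It acts on $GL_n(I)$ by conjugation through $SL_n(\oo)$, and its action on $H_\bullet(F(I))$ commutes with that of $\pi_1B(I)$.

\begin{prop}[\cite{pickel}; \cite{sw}, \S5]\label{malcev}
Let $J$ be a nilpotent ring. The rational chain complex of the group $1+J$ is joined to the Chevalley--Eilenberg complex $\bigwedge^\bullet J_\zq$ by a chain of quasi-isomorphisms which is natural in $J$. \hfill$\qed$
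\end{prop}

Indeed, $1+J_\zq$ is the Malcev completion of $1+J$, and its Lie algebra is $J_\zq$.

\begin{prop}[\cite{goodwillie}]\label{good}
Let $W$ be a $\zq$-vector space with the zero product. Then $K_j(W)\otimes\zq$ is naturally isomorphic to the cyclic homology group $HC_{j-1}(W)$, which is a quotient of $W^{\otimes j}$. \hfill$\qed$
\end{prop}

\section{Nilpotent Chains}\label{chains}

For a $\zq$-algebra $J$, put $C_\bullet(J)=\bigwedge^\bullet\gl(J)$. Let $N_\bullet(J)$ be the subcomplex defined in the introduction, and $\N_\bullet(J)$ its homology. The modules $C_k(J)$ and $N_k(J)$ are algebraic, and they depend only on the vector space $J$. Since $SL_n(\zz)$ is transitive on complete flags in $\zq^n$, it suffices to use $SL_n(\zz)$-conjugates in the definition.

\begin{lemma}\label{noinv}
If $k>0$, then $N_k(J)$ and $\N_k(J)$ have no nonzero invariants.
\end{lemma}

\begin{proof}
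The module $N_k(J)$ is generated by weight vectors whose weights are sums of $k$ positive roots. So it has no nonzero trivial quotient, and it is semisimple.
\end{proof}

Let $Y(I)$ be the homotopy fiber of $X_n(I^+)\ra\X_n(\oo)$. By Corollary \ref{conn}, we have a natural $\pi$-equivariant map
\begin{equation}\label{YF}
Y(I)\lra F(I)\qquad\text{which is $(n-\sr I^+)$-connected.}
\end{equation}
We now find a chain model for $Y(I)$. Let $\V$ be the set of pairs $v=(\sigma,gU_\sigma(\oo))$ with $g\in SL_n(\oo)$, ordered by inclusion in both entries. Put $\uu_v=g(\uu_\sigma\otimes\oo)g^{-1}$. Denote rational singular chains by $S_\bullet$.

\begin{prop}\label{model}
There is a diagram of nonempty spaces $L_v$, $v\in\V$, independent of $I$, such that $H_\bullet(Y(I))$ is naturally the homology of
$$D_\bullet(I)=\hocolim_{v\in\V}\ S_\bullet(L_v)\otimes\textstyle\bigwedge^\bullet(\uu_v\otimes I_\zq).$$
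The augmentations $S_\bullet(L_v)\ra\zq$ define a chain map $\varepsilon:D_\bullet(I)\ra N_\bullet(I_\zq)$, and the map which it induces on homology is $\pi$-equivariant. If $I^2=0$, then $\varepsilon$ followed by the inclusion into $C_\bullet(I_\zq)$ induces the map $H_\bullet(Y(I))\ra H_\bullet(GL_n(I))$.
\end{prop}

\begin{proof}
Since $U_\sigma\cap U_\tau=U_{\sigma\cap\tau}$, the space $X_n(I^+)$ is the homotopy colimit of the $BU_\sigma(I^+)$. Hence $Y(I)$ is the homotopy colimit of the homotopy fibers $Y_\sigma$ of the composites
$$BU_\sigma(I^+)\lra BU_\sigma(\oo)\lra\X_n(\oo).$$
Let $L_\sigma$ be the homotopy fiber of the second map. We have $U_\sigma(I^+)=U_\sigma(I)\rtimes U_\sigma(\oo)$. So the first map is the bundle with fiber $BU_\sigma(I)$ associated to the conjugation action, and $Y_\sigma$ is its pullback to $L_\sigma$.

The map $L_\sigma\ra BU_\sigma(\oo)$ factors through the homotopy fiber of $BU_\sigma(\oo)\ra BGL_n(\oo)$. This is the covering space $GL_n(\oo)\times_{U_\sigma(\oo)}EU_\sigma(\oo)$, whose components correspond to the cosets $gU_\sigma(\oo)$. Over such a component the bundle is trivialized by $(g,e,b)\mapsto gbg^{-1}$. It becomes a product with $B(gU_\sigma(I)g^{-1})$, and the projection to this factor is the map to $BGL_n(I)$. These trivializations are compatible as $\sigma$ varies. Let $L_v$ be the part of $L_\sigma$ over the component $gU_\sigma(\oo)$. It is nonempty exactly when $g$ lies in the image $SL_n(\oo)$ of $\pi$. We obtain
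$$Y(I)\simeq\hocolim_{v\in\V}\ L_v\times B(1+\uu_v\otimes I).$$
An element of $\pi$ with image $g$ acts by maps $L_v\ra L_{gv}$ on the first factor and by conjugation on the second. Now apply Proposition \ref{malcev} to the nilpotent rings $\uu_v\otimes I$. For the last assertion, apply it also to their inclusions into $M_n(I)$.
\end{proof}

\section{The Case $I^2=0$}\label{squarezero}

In this section $W$ is a finite dimensional $\zq$-vector space with the zero product. Multiplication by $2$ is an automorphism of the ring $W$, so it acts on everything constructed above. By the part of {\em weight} $k$ we mean the generalized eigenspace for the eigenvalue $2^k$. The group $GL_n(W)$ is the additive group $M_n(W)$, so $H_q(GL_n(W))=C_q(W)$ has weight $q$.

\begin{lemma}\label{weights}
The space $H_q(F(W))$ is a sum of parts of weight at least $q$. The part of weight $q$ maps injectively to $C_q(W)$.
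\end{lemma}

\begin{proof}
The determinant identifies $K_1(W)$ with $W$, and the map $M_n(W)\ra K_1(W)$ is the trace. Let $\widetilde B$ be the universal cover of $B(W)$. Then $F(W)$ is the homotopy fiber of a map $B(\sll\otimes W)\ra\widetilde B$, and we get a spectral sequence
$$E^2_{a,b}=\textstyle\bigwedge^a(\sll\otimes W)\otimes H_b(\Omega\widetilde B)\Longrightarrow H_{a+b}(F(W)).$$
The algebra $H_\bullet(\Omega\widetilde B)$ is generated by the groups $K_j(W)\otimes\zq$, $j\ge 2$, placed in degree $j-1$. These have weight $j$ by Proposition \ref{good}. So $E^2_{a,0}$ has weight $a$, while for $b>0$ all weights in $E^2_{a,b}$ exceed $a+b$. The weight $q$ part of $H_q(F(W))$ is therefore detected by the edge map to $E^2_{q,0}\subset C_q(W)$.
\end{proof}

On $Y(W)$ the inequality goes the other way. All brackets vanish, so $D_\bullet(W)$ is the direct sum of the complexes $\hocolim_v S_\bullet(L_v)\otimes\bigwedge^k(\uu_v\otimes W)$, shifted up by $k$. Write $P_{p,k}(W)$ for the $p$th homology of the unshifted complex. Then
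\begin{equation}\label{split}
H_q(Y(W))=\bigoplus_{p+k=q}P_{p,k}(W),\qquad P_{p,k}(W)\text{ of weight }k.
\end{equation}
The map $\varepsilon$ kills $P_{p,k}(W)$ for $p>0$. It sends $P_{0,k}(W)$ onto $N_k(W)$ for every $k$, because the spaces $L_v$ are nonempty.

\begin{prop}\label{pure}
\begin{enumerate}
\item Let $\oo=\zz$ and $p+k\le n-3$. If $p>0$, then $P_{p,k}(W)=0$. If $p=0$, then $P_{0,k}(W)\ra N_k(W)$ is bijective.
\item Let $\oo=\zq$ and $q\le n-1$. Then $H_q(F(W))\ra C_q(W)$ is injective, with image $N_q(W)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\oo=\zz$, then $\sr W^+=2$. By (\ref{YF}), the map $H_q(Y(W))\ra H_q(F(W))$ is bijective for $q\le n-3$. The source has weights at most $q$ and the target has weights at least $q$. So both have weight exactly $q$, and both inject into $C_q(W)$ by Lemma \ref{weights}. This proves (1).

If $\oo=\zq$, then $\sr W^+=1$, and the same map is surjective for $q\le n-1$. Again $H_q(F(W))$ has weight $q$ and injects into $C_q(W)$. Its image is that of $H_q(Y(W))$, namely $N_q(W)$.
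\end{proof}

\section{The Homology of $GL_n(I)$}\label{main}

We can now prove the first theorem of the introduction. In this section and in Section \ref{stab}, $I$ is an ideal in a ring $R$ with $\sr R\le s$, where $n>s\ge 3$.

\begin{theorem}\label{fiber}
For $q\le n-s$ there is a natural $\pi$-equivariant surjection $\N_q(I_\zq)\ra H_q(F(I))$. It is bijective for $q<n-s$.
\end{theorem}

\begin{proof}
Filter $D_\bullet(I)$ and $N_\bullet(I_\zq)$ by exterior degree. The Lie algebra differential lowers this degree. So the associated graded map of $\varepsilon$ is the map $\varepsilon$ for the vector space $W=I_\zq$ with the zero product. Both $P_{p,k}$ and $N_k$ commute with filtered colimits, so Proposition \ref{pure}(1) holds for this $W$ even if it is infinite dimensional.

The cone of the $k$th graded piece of $\varepsilon$ has the following homology: the cokernel of $P_{0,k}\ra N_k$ in degree $k$, its kernel in degree $k+1$, and $P_{p,k}$ in degree $k+p+1$ for $p>0$. The cokernel is always zero, and the other groups vanish in degrees at most $n-2$. Hence the cone of $\varepsilon$ is acyclic in degrees at most $n-2$, and
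$$H_q(Y(I))\cong\N_q(I_\zq)\qquad\text{for } q\le n-3.$$
By (\ref{sr}) and (\ref{YF}), the map $Y(I)\ra F(I)$ is $(n-s)$-connected. Since $n-s\le n-3$, the theorem follows.
\end{proof}

In particular $F(I)$ is connected, and $GL_n(I)$ maps onto $K_1(I)$. Let $S$ be a subgroup of $K_1(I)$, let $\Gamma$ be its preimage in $GL_n(I)$, and let $B_S$ be the corresponding cover of $B(I)$. For example, if $R$ is commutative and $S=SK_1(I)$ is the kernel of the determinant, then $\Gamma=SL_n(I)$.

\begin{theorem}\label{mainthm}
Let $i\le n-s$. The $SL_n(\zz)$-module $H_i(\Gamma)$ is algebraic, and its invariants map isomorphically onto $H_i(B_S)$. The complement $H_i(\Gamma)'$ has a natural finite filtration whose quotients are subquotients of the groups $H_{i-q}(B_S,H_q(F(I)))$, $0<q\le i$.
\end{theorem}

\begin{proof}
Consider the Serre spectral sequence
$$E^2_{p,q}=H_p(B_S,H_q(F(I)))\Longrightarrow H_{p+q}(\Gamma).$$
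The group $\pi$ acts on it, and on $E^2$ it acts through the coefficients. So the action on the row $q=0$ is trivial. If $0<q\le n-s$, then by Theorem \ref{fiber} and Lemma \ref{noinv} the module $H_q(F(I))$ is algebraic without invariants. Its isotypic decomposition is preserved by $\pi_1B_S$, so $E^2_{p,q}$ is also algebraic without invariants. Thus no differential leaves $E_{i,0}$. It follows that $H_i(\Gamma)\ra H_i(B_S)$ is surjective, and that its kernel is filtered by the nontrivial algebraic modules $E^\infty_{i-q,q}$, $q>0$.

Finally, every extension of algebraic $SL_n(\zz)$-modules splits. Indeed, $H^1(SL_n(\zz),V)=0$ for all finite dimensional rational representations $V$ \cite{rag}, and hence for direct sums of them, since $SL_n(\zz)$ is finitely generated.
\end{proof}

\section{Comparison with the Lie Algebra}\label{lie}

Let $J$ be a $\zq$-algebra, and let $\overline C_\bullet$ be the complex of $SL_n(\zq)$-coinvariants of $C_\bullet=C_\bullet(J)$. By the theorem of Loday, Quillen and Tsygan \cite[Ch. 10]{loday}, the homology of $\overline C_\bullet$ in degrees less than $n$ is the free graded commutative algebra on $HC_{\bullet-1}(J)$. The next result is therefore the Lie algebra analogue of Theorem \ref{fiber}.

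\begin{prop}\label{liess}
There is a natural first quadrant spectral sequence of algebraic modules, converging to $H_\bullet(\gl(J))$, with
$$E^1_{p,q}=\overline C_p\otimes\N_q(J)\qquad\text{for }p+q\le n-2.$$
If $J$ is commutative and $q\le n-3$, then $d^1:E^1_{1,q}\ra E^1_{0,q}$ is zero.
\end{prop}

\begin{proof}
The projection $\rho:C_\bullet\ra\overline C_\bullet$ is a map of differential graded coalgebras. Let $\Delta$ be the coproduct, and define subcomplexes
$$\Phi_p=\{c\in C_\bullet:(\rho\otimes 1)\Delta c\in\overline C_{\le p}\otimes C_\bullet\}.$$
By coassociativity, $(\rho\otimes1)\Delta$ induces an injective chain map $\Phi_p/\Phi_{p-1}\ra\overline C_p\otimes\Phi_0$, where the target has the differential of $\Phi_0$. We claim that in degrees at most $n-1$ this map is bijective and $\Phi_0=N_\bullet(J)$. The claim gives the stated $E^1$-term.

The claim involves only the vector space $J$ and is compatible with filtered colimits. So we may take $J$ to be a finite dimensional space $W$ with the zero product. The dual $C^\bullet$ of $C_\bullet$ is then the algebra $H^\bullet(GL_n(W))$. The annihilator of $\Phi_p$ is the ideal generated by the invariants of degree greater than $p$.

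Take $\oo=\zq$. By Proposition \ref{pure}(2), in degrees at most $n-1$ the restriction $C^\bullet\ra H^\bullet(F(W))$ is surjective and its target is the dual $N^\bullet$ of $N_\bullet(W)$. Choose an equivariant linear section. By the Leray--Hirsch theorem, the product map
$$H^\bullet(B(W))\otimes N^\bullet\lra C^\bullet$$
is bijective in these degrees. It is equivariant, with the trivial action on the first factor. By Lemma \ref{noinv}, the first factor is therefore the algebra of invariants. So in degrees at most $n-1$, the algebra $C^\bullet$ is free over its invariants, and its quotient by the invariants of positive degree is $N^\bullet$. This is the dual of the claim.

Suppose now that $J$ is commutative. The trace identifies $\overline C_1$ with $J$. Let $x\in J$, let $\tilde x\in\gl(J)$ be the corresponding scalar matrix, and let $z\in N_q(J)$ be a cycle. Since $\tilde x$ is invariant, $\tilde x\wedge z$ lies in $\Phi_1$ and represents $nx\otimes[z]$. Since $\tilde x$ is central, $\tilde x\wedge z$ is a cycle. Such classes span $E^1_{1,q}$.
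\end{proof}

\begin{cor}\label{transfer}
Let $\{J_r\}$ be an inverse system of commutative $\zq$-algebras such that $\{H_q(\gl(J_r))'\}$ is pro-zero for every $q$. Then $\{\N_q(J_r)\}$ is pro-zero for $0<q\le n-3$.
\end{cor}

\begin{proof}
We use induction on $q$. By Lemma \ref{noinv}, $\N_q(J_r)$ maps into $H_q(\gl(J_r))'$. The kernel is filtered by the images of the differentials $d^p:E^p_{p,q+1-p}\ra E^p_{0,q}$. We have seen that $d^1=0$. Also $d^{q+1}=0$, since its source is a trivial module. The remaining sources are subquotients of $\overline C_p\otimes\N_j(J_r)$ with $0<j<q$, and these systems are pro-zero by induction.
\end{proof}

\begin{cor}\label{unital}
If $J$ is a $\zq$-algebra with unit, then $\N_q(J)=0$ for $0<q\le n-3$.
\end{cor}

\begin{proof}
The subalgebra $\sll(\zq)$ of $\gl(J)$ acts trivially on $H_\bullet(\gl(J))$. If $J$ is commutative, we may therefore apply Corollary \ref{transfer} to the constant system $J$. In general, write $J=\zq\oplus W$ and filter $N_\bullet(J)$ by the number of factors with entries in $W$. This filtration is finite in each degree. The associated graded complex is $N_\bullet(\zq\ltimes W)$, where $W$ has the zero product, and this algebra is commutative.
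\end{proof}

The powers of an ideal have no unit, but the next lemma provides a substitute.

\begin{lemma}\label{hankel}
Let ${\mathfrak a}$ be an ideal in a commutative Noetherian $\zq$-algebra $A$ with unit. Then $\{H_k(\gl({\mathfrak a}^r))'\}$ is pro-zero for every $k$.
\end{lemma}

\begin{proof}
Suppose first that ${\mathfrak a}=tA$. Since $A$ is Noetherian, $t^rA$ embeds in $A[1/t]$ for all large $r$. Fix such an $r$ and a diagonal matrix $h\in M_n(\zq)$. For $a\in\zz$, let $\theta_a$ be the adjoint action of $h\otimes t^a$ on $C_\bullet(A[1/t])$. The $\theta_a$ are commuting chain maps.

Consider a $k$-fold tensor product of elements of the form $e_{ij}\otimes x$, and let $w_1,\dots,w_k$ be the eigenvalues of $\operatorname{ad}h$ on its factors. On such tensors $\theta_a$ acts as $\sum_l w_lt_l^a$, where $t_l$ multiplies the $l$th factor by $t$. The square matrix $(\sum_l w_lt_l^{ir}t_l^{-jr})_{0\le i,j\le k}$ has size $k+1$ and factors through a matrix of size $k$. Hence
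$$\det(\theta_{(i-j)r})_{0\le i,j\le k}=0\qquad\text{on }C_k(A[1/t]).$$
The diagonal term of this determinant is $\theta_0^{k+1}$. Every other term is, up to sign, the product of an operator $\theta_a$ with $a\ge r$ and of $k$ operators $\theta_b$ with $b\ge-kr$.

Put $r'=(k^2+1)r$, and let $z$ be a cycle in $C_k(t^{r'}A)$. The $k$ operators $\theta_b$ carry $z$ to a cycle in $C_k(t^rA)$. The operator $\theta_a$ carries this cycle to a boundary in $C_\bullet(t^rA)$, because $h\otimes t^a$ lies in $\gl(t^rA)$. Thus $\theta_0^{k+1}$ kills the class of $z$ in $H_k(\gl(t^rA))$. So does $\theta_0$, as it is semisimple. Since $h$ was arbitrary, the image of $H_k(\gl(t^{r'}A))$ in $H_k(\gl(t^rA))$ is an algebraic module with only the weight zero. It is therefore trivial.

In general we use induction on the number of generators. Write ${\mathfrak a}={\mathfrak b}+tA$, where the lemma holds for ${\mathfrak b}$. The ideals ${\mathfrak b}^r+t^mA$ define the same pro-system as the powers of ${\mathfrak a}$. Consider the Hochschild--Serre spectral sequences
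$$E^2_{p,q}(r,m)=H_p\bigl(\gl(t^m(A/{\mathfrak b}^r)),H_q(\gl({\mathfrak b}^r))\bigr)\Longrightarrow H_{p+q}(\gl({\mathfrak b}^r+t^mA)).$$
Given $r$, choose $r'$ so that $\sll(\zq)$ acts trivially on the image $M$ of $H_q(\gl({\mathfrak b}^{r'}))$ in $H_q(\gl({\mathfrak b}^r))$. The annihilator of $M$ in $\gl(A)$ is an ideal containing $\sll(\zq)$ and the scalar matrices, so it is all of $\gl(A)$. Hence for $m'\ge m$ the map $E^2_{p,q}(r',m')\ra E^2_{p,q}(r,m)$ factors through
$$H_p(\gl(t^{m'}(A/{\mathfrak b}^r)))\otimes M\lra H_p(\gl(t^m(A/{\mathfrak b}^r)))\otimes M.$$
By the principal case for the ring $A/{\mathfrak b}^r$, this map has trivial image for large $m'$. So each system $\{E^2_{p,q}(r,m)'\}$ is pro-zero, and the lemma follows.
\end{proof}

\section{Stability and Completion}\label{stab}

Keep the notation of Section \ref{main}.

\begin{theorem}\label{stability}
If $I_\zq$ has a unit, then $H_i(\Gamma)\ra H_i(B_S)$ is bijective for $i\le n-s$. In particular, $H_i(GL_n(R))\ra H_i(GL(R))$ is bijective for $i\le n-s$.
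\end{theorem}

\begin{proof}
By Corollary \ref{unital} and Theorem \ref{fiber}, we have $H_q(F(I))=0$ for $0<q\le n-s$. Now apply Theorem \ref{mainthm}. If $I=R$, then $I^+\cong\zz\times R$ and $B(I)\simeq BGL(R)^+$.
\end{proof}

The hypothesis holds whenever $R/I$ is a torsion group. So the theorem covers all principal congruence subgroups of finite index, with a range that does not depend on the level.

If $R$ is commutative, write $K^r=SL_n(I^r)$ and $K=K^1$. Let $SB(I^r)$ be the cover of $B(I^r)$ corresponding to $SK_1(I^r)$.

\begin{theorem}\label{pro}
Let $R$ be commutative and Noetherian, and let $i\le n-s$. The maps
$$\{H_i(GL_n(I^r))\}\lra\{H_i(B(I^r))\},\qquad\{H_i(K^r)\}\lra\{H_i(SB(I^r))\}$$
are surjective with pro-zero kernels. Moreover, for each $r$ there is an $r'$ such that $GL_n(R)$ acts trivially on the image of $H_i(K^{r'})\ra H_i(K^r)$.
\end{theorem}

\begin{proof}
By Lemma \ref{hankel} and Corollary \ref{transfer}, the system $\{\N_q((I^r)_\zq)\}$ is pro-zero for $0<q\le n-s$. So is its quotient $\{H_q(F(I^r))\}$, and so is the homology of any system of base spaces with these coefficients. The first assertion now follows from Theorem \ref{mainthm}.

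It also follows that $SL_n(\zz)$ acts trivially on the image of $H_i(K^{r'})\ra H_i(K^r)$ for large $r'$. This image is a $GL_n(R)$-module. Hence the normal closure of $SL_n(\zz)$, which contains the elementary group $E_n(R)$, acts trivially too. Apply this with $2n$ in place of $n$. By the first assertion, the map $\{H_i(SL_n(I^r))\}\ra\{H_i(SL_{2n}(I^r))\}$ has pro-zero kernel. It carries the action of $g\in GL_n(R)$ to that of $\operatorname{diag}(g,g^{-1})\in E_{2n}(R)$. This proves the second assertion.
\end{proof}

Define the $I$-adic continuous cohomology of $K$ by $H^p_I(K)=\varinjlim H^p(K/K^r)$, and put $A^q=\varinjlim H^q(K^r)$. For $q\le n-s$, the theorem shows that $A^q=\varinjlim H^q(SB(I^r))$. In particular, this space is independent of $n$ and $GL_n(R)$ acts trivially on it.

\begin{cor}\label{adic}
Suppose in addition that $R/I$ is a finitely generated abelian group. There is a multiplicative $SL_n(\zz)$-equivariant spectral sequence converging to $H^\bullet(K)$, with
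$$E_2^{p,q}=H^p_I(K)\otimes A^q\qquad\text{for }q\le n-s.$$
\end{cor}

\begin{proof}
Take the direct limit of the Hochschild--Serre spectral sequences for the subgroups $K^r\subset K$. By Theorem \ref{pro}, the image of $H^q(K^r)$ in $H^q(K^{r'})$ consists of $K$-invariants for large $r'$. So in computing $\varinjlim H^p(K/K^r,H^q(K^r))$ we may replace the coefficients by their invariants. The groups $K/K^r$ are finitely generated and nilpotent, so trivial coefficients can be taken outside.
\end{proof}

\section{The Cohomology of $K(R)$}\label{coho}

Now let $R=\zz[t]$ and $I=(t)$, or $R=\zz[t,t^{-1}]$ and $I=(t-1)$. Then $R=I^+$ and $K=K(R)$, and we may take $s=3$. By \cite[\S3]{knudson}, the filtration $K^\bullet$ is the lower central series, and the Malcev Lie algebra of $K/K^r$ is $\sll\otimes T\zq[T]/(T^r)$. Thus $H^\bullet_I(K)=H^\bullet_{\cts}(K)$, and for both rings this is the continuous cohomology of the Lie algebra $\sll\otimes T\zq[[T]]$. That cohomology is known.

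\begin{prop}[\cite{gl}; \cite{kostant}]\label{GL}
Each $H^p_{\cts}(K)$ is a finite dimensional algebraic module, and no irreducible module occurs twice in $\bigoplus_pH^p_{\cts}(K)$. For $p<n$ we have $H^p_{\cts}(K)\cong\bigoplus_{|\lambda|=p}V_\lambda$. \hfill$\qed$
\end{prop}

In \cite{gl} the constituents are indexed by the distinct affine weights $w\hat\rho-\hat\rho$, where $w$ is a minimal coset representative of length $p$ in the affine Weyl group and $\hat\rho$ is the affine Weyl vector. They remain distinct as $\sll$-modules because all the $w\hat\rho$ have the same level and the same norm.

\begin{theorem}\label{kernels}
In degrees at most $n-3$, the cup product gives isomorphisms
\begin{eqnarray*}
H^\bullet(K(\zz[t]))&\cong&H^\bullet_{\cts}(K(\zz[t])),\\
H^\bullet(K(\zz[t,t^{-1}]))&\cong&H^\bullet_{\cts}(K(\zz[t,t^{-1}]))\otimes\zq[y_6,y_{10},y_{14},\dots],
\end{eqnarray*}
where $y_j$ is an $SL_n(\zz)$-invariant class of degree $j$.
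\end{theorem}

\begin{proof}
Use the spectral sequence of Corollary \ref{adic}. In the rows $q\le n-3$, the term $E_2^{p,q}$ is a sum of copies of $H^p_{\cts}(K)$. Every differential changes $p$, so by Proposition \ref{GL} every differential leaving these rows is zero. Thus $E_\infty=E_2$ in total degree at most $n-3$. The trivial module occurs only in the column $p=0$. Therefore, for $q\le n-3$, the invariants of $H^q(K)$ map isomorphically onto $A^q$. By Theorem \ref{mainthm} these invariants are $H^q(SB(I))$. Since the spectral sequence is multiplicative, the map
$$H^\bullet_{\cts}(K)\otimes H^\bullet(SB(I))\lra H^\bullet(K)$$
is bijective in degrees at most $n-3$.

It remains to identify $SB(I)$, which we do with the Fundamental Theorem of algebraic $K$-theory \cite{quillen}. For $R=\zz[t]$ it says that $B(I)$ is contractible. For $R=\zz[t,t^{-1}]$ it says that $K_j(I)\cong K_{j-1}(\zz)$ for $j\ge 1$. Here $K_1(I)$ is generated by the unit $t$, so $SK_1(I)=0$ and $SB(I)$ is the universal cover of $B(I)$. By Borel's theorem \cite{borel}, its rational homotopy groups have dimension one in degrees $6,10,14,\dots$ and vanish otherwise. Since it is an infinite loop space, its cohomology is the stated polynomial ring.
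\end{proof}

The relative completion of $SL_n(\zz[t])$ is $SL_n(\zq[[T]])$ \cite{knudson}, and its irreducible representations are those of $SL_n(\zq)$. We can now find the cohomology of $SL_n(\zz[t])$ with coefficients in any of them, in a range independent of the representation.

\begin{cor}\label{twisted}
Let $V$ be an irreducible rational representation of $SL_n(\zq)$, on which $SL_n(\zz[t])$ acts by setting $t=0$. Let $i\le n-3$. If $V\cong V_\lambda$ with $|\lambda|\le i$, then
$$H^i(SL_n(\zz[t]),V)\cong H^{i-|\lambda|}(SL_n(\zz)).$$
Otherwise $H^i(SL_n(\zz[t]),V)=0$.
\end{cor}

\begin{proof}
By \cite{lisun}, $H^a(SL_n(\zz),V')=0$ if $a\le n-2$ and $V'$ is a nontrivial irreducible rational representation. So for $a\le n-2$ and $b\le n-3$, the Hochschild--Serre spectral sequence for $K\subset SL_n(\zz[t])$ has
$$E_2^{a,b}=H^a(SL_n(\zz))\otimes(H^b_{\cts}(K)\otimes V)^{SL_n(\zz)}.$$
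The dual of $V_\lambda$ corresponds to the transposed partition. Hence the second factor is one dimensional if $V\cong V_\lambda$ with $|\lambda|=b$, and it is zero otherwise. At most one row is nonzero in this region, and the result follows.
\end{proof}

The argument above stops at degree $n-3$ because $\zz[t]$ has stable rank three. We expect that one more degree is available.

\begin{conj}
The map $H^{n-2}_{\cts}(K(\zz[t]))\ra H^{n-2}(K(\zz[t]))$ is bijective.
\end{conj}

The proof of Theorem \ref{kernels} shows that this map is injective.

\end{document}
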